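\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amsmath}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}

\begin{document}

\title{\bf The sharp Sobolev constants of all orders on minimal submanifolds of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On an $n$-dimensional minimal submanifold of Euclidean space, of any codimension, the Sobolev inequality for $(-\Delta)^s$ holds with the sharp Euclidean constant for every $0<s<n/2$. By duality this is a Hardy-Littlewood-Sobolev inequality for the Green function. We prove that the latter holds, with Lieb's constant, for every symmetric Markov semigroup that satisfies the Euclidean logarithmic Sobolev inequality.
\end{abstract}

\section{Introduction}

The subject of this paper is the Sobolev inequality of order $0<s<n/2$,
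\begin{equation}\label{sob}
\|L^{s/2}u\|_2^2\ \ge\ S_{n,s}\,\|u\|_{\frac{2n}{n-2s}}^2\ ,
\qquad
S_{n,s}=(4\pi)^s\,\frac{\Gamma(\frac n2+s)}{\Gamma(\frac n2-s)}
\left[\frac{\Gamma(\frac n2)}{\Gamma(n)}\right]^{\frac{2s}{n}} .
\end{equation}
For $L=-\Delta$ on $\R^n$ it is a theorem of Lieb \cite{Lieb} that (\ref{sob}) holds and that $S_{n,s}$ is sharp. The inequality has an equivalent, dual formulation, the Hardy-Littlewood-Sobolev inequality
\begin{equation}\label{hls}
(f,L^{-s}g)\ \le\ S_{n,s}^{-1}\,\|f\|_{\frac{2n}{n+2s}}\|g\|_{\frac{2n}{n+2s}}\ .
\end{equation}
We ask whether these inequalities survive, with the same constant, when $\R^n$ is replaced by an $n$-dimensional minimal submanifold of $\R^D$.

Sobolev inequalities on submanifolds go back to Allard \cite{Allard} and to Michael and Simon \cite{MS}, whose constants are not sharp. A long-standing conjecture says that minimal submanifolds satisfy the Euclidean isoperimetric inequality. By symmetrization for the heat equation (see \cite{Bandle}) this would imply (\ref{sob}) for all $s$. Brendle \cite{B1} proved the conjecture in codimension at most two. In higher codimension it is open, and one has to approach its consequences one at a time. Brendle \cite{B2} obtained the sharp logarithmic Sobolev inequality in every codimension. Balogh, Krist\'aly and Mester \cite{BKM} found first order $L^p$ inequalities whose constants do not depend on the codimension and are asymptotically sharp as $n\to\infty$. Recently Case and Mengesha \cite{CM} proved the sharp inequality for $s=1$ in every codimension, with a conformally invariant mean curvature term; for hypersurfaces in Cartan-Hadamard manifolds see \cite{OAI}.

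As far as we know, the sharp inequality in arbitrary codimension has not been established for any $s\ne1$, not even for $\int|\Delta u|^2$. We settle all orders at once. Let $\Sigma$ be an $n$-dimensional manifold immersed in $\R^D$, not necessarily complete or minimal. Let $H$ be its mean curvature vector, that is, the trace of the second fundamental form.

\begin{thm}\label{main}
Let $L$ be the Friedrichs extension of $-\Delta+\frac14|H|^2$ from $C_c^\infty(\Sigma)$. Then (\ref{sob}) holds for every $0<s<n/2$ and every $u$ in the domain of $L^{s/2}$. There is no $\Sigma$ on which $S_{n,s}$ can be replaced by a larger number. In particular, if $\Sigma$ is minimal and $1\le k<n/2$ is an integer, then
\begin{equation}
\int_\Sigma u\,(-\Delta)^ku\ \ge\ S_{n,k}\left(\int_\Sigma|u|^{\frac{2n}{n-2k}}\right)^{\frac{n-2k}{n}}
\qquad\text{for all } u\in C_c^\infty(\Sigma)\ .
\end{equation}
\end{thm}

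The strategy is the one by which Benguria, Frank and Loss \cite{BFL} found the sharp Hardy-Sobolev-Maz'ya constant in three dimensions. One writes the Green function of a fractional power as an integral of the heat kernel, compares it with the Euclidean one to get (\ref{hls}) with Lieb's constant, and returns to (\ref{sob}) by duality. In \cite{BFL} the comparison is pointwise. A pointwise bound by the Riesz kernel is available on minimal submanifolds as well (see \cite{CLY}), but it is not enough. Already on a pair of parallel hyperplanes the constant of the Riesz kernel is at least $2^{1-2s/n}$ times too large.

We compare instead the $L^q\to L^{p'}$ norms of the two heat semigroups. The difficulty is that these norms are attained by Gaussians, while the optimizers of (\ref{hls}) are powers of $1+|x|^2$. The new part of the paper is a way of passing from the former to the latter without loss. It uses no geometry, so we state it in general.

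Let $L\ge0$ be a selfadjoint operator on $L^2$ of a $\sigma$-finite measure space, and let $\E(v)=\|L^{1/2}v\|_2^2$. We call $L$ a Markov generator if $0\le f\le1$ implies $0\le e^{-tL}f\le1$.

\begin{thm}\label{general}
Let $L$ be a Markov generator and $n>0$ a real number. Suppose that
\begin{equation}\label{lsi}
\int v^2\log v^2\ \le\ \frac n2\log\left(\frac{2}{\pi en}\,\E(v)\right)
\end{equation}
for all nonnegative $v\in L^1\cap L^\infty$ in the form domain with $\|v\|_2=1$. Then (\ref{sob}) and (\ref{hls}) hold for every $0<s<n/2$.
\end{thm}

Inequality (\ref{lsi}) is the sharp logarithmic Sobolev inequality of $\R^n$ \cite{Weissler}. That it implies (\ref{sob}) with \emph{some} constant is classical \cite{Varopoulos,Davies}. On $\R^n$ it can be recovered from the sharp Sobolev inequality by letting the dimension tend to infinity \cite{BP}. Theorem \ref{general} shows that one can go in the opposite direction and keep the sharp constant, in each fixed dimension. Lieb's theorem is not used in the proof, so we also get a new derivation of it. For other proofs without rearrangements see \cite{FL} and, for $s=1$, \cite{CCL}.

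Another consequence concerns Perelman's entropy \cite{Perelman}. For an $n$-dimensional Riemannian manifold with scalar curvature $R$ it is defined by
\begin{equation}
\nu=\inf\left\{\int\Big(\tau\big(4|\nabla v|^2+Rv^2\big)-v^2\log v^2\Big)-\frac n2\log(4\pi\tau)-n\right\},
\end{equation}
where the infimum is over $\tau>0$ and $v\in C_c^\infty$ with $\|v\|_2=1$.

\begin{thm}\label{perelman}
If $R\ge0$ and $\nu>-\infty$, then for $0<s<n/2$
\begin{equation}
\big\|(-\Delta+\tfrac14R)^{s/2}u\big\|_2^2\ \ge\ e^{2s\nu/n}\,S_{n,s}\,\|u\|_{\frac{2n}{n-2s}}^2\ .
\end{equation}
\end{thm}

Indeed, the definition of $\nu$ says that $e^{-2\nu/n}(-\Delta+\frac14R)$ satisfies (\ref{lsi}), in the form (\ref{lsilin}) below. On $\R^n$, where $\nu=0$, the constant is sharp.

The paper is organized as follows. In Section \ref{green} we bound the Green function of $L^s$ in terms of $L^p$ norms with varying exponents. In Section \ref{lp} we deduce (\ref{hls}) and prove Theorems \ref{main} and \ref{general}. The computations with Gamma functions are in the Appendix.

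\section{The Green function}\label{green}

Throughout we fix $0<s<n/2$ and write
\begin{equation}
h=\frac n2\ ,\qquad \beta=h+s\ ,\qquad \sigma=h-s\ .
\end{equation}
By minimizing over $\lambda$ one sees that (\ref{lsi}) is equivalent to
\begin{equation}\label{lsilin}
\int v^2\log v^2\le\lambda\,\E(v)-h\log(\pi e^2\lambda)\qquad\text{for all }\lambda>0\ .
\end{equation}

The only geometric input is Brendle's theorem \cite{B2}. It states that for a compact $n$-dimensional submanifold without boundary in a Euclidean space of any dimension, and for a positive smooth function $f$ on it,
\begin{equation}\label{brendle}
\int f\big(\log f+n+h\log4\pi\big)-\int\frac{|\nabla f|^2}{f}-\int f|H|^2\le\Big(\int f\Big)\log\Big(\int f\Big)\ .
\end{equation}

\begin{lm}\label{geom}
The operator $L$ of Theorem \ref{main} is a Markov generator and satisfies (\ref{lsi}).
\end{lm}

\begin{proof}
The Markov property holds because the potential is nonnegative. Let $v\in C_c^\infty(\Sigma)$ with $\|v\|_2=1$. Choose a compact smooth domain that contains the support of $v$ in its interior, and let $\Sigma'$ be its double. Let $F:\Sigma'\to\R^D$ be a smooth map that agrees with the given immersion near the support of $v$, and let $\psi$ be any Euclidean embedding of $\Sigma'$. Then $(F,\varepsilon\psi)$ is an embedding. Apply (\ref{brendle}) to it with $f=v^2+\delta$, and use $|\nabla f|^2/f\le4|\nabla v|^2$. Letting first $\delta\to0$ and then $\varepsilon\to0$ gives (\ref{lsilin}) with $\lambda=4$. The other values of $\lambda$ follow by dilating the immersion.

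By mollification the inequality extends to bounded, compactly supported functions in the form domain. If $0\le v\in L^1\cap L^\infty$ is in the form domain, take $\varphi_k\in C_c^\infty$ converging to $v$ in the form norm and almost everywhere. Then $v_k=\min\{v,\varphi_k^+\}$ converges in the same sense. Since $|v_k^2\log v_k^2|\le Cv$, we can pass to the limit.
\end{proof}

The second half of this proof applies equally to the operator in Theorem \ref{perelman}. From now on $L$ is as in Theorem \ref{general}, and $P_t=e^{-tL}$. The next lemma says that the $L^q\to L^{p'}$ norm of $P_t$ is at most that of the Euclidean heat semigroup. It is known \cite{Weissler,BCL}, and we recall the computation in order to fix the constant.

\begin{lm}\label{heat}
Let $1<p,q<\infty$ and $\kappa=\frac1p+\frac1q-1>0$. Then
\begin{equation}\label{heatbound}
(f,P_tg)\le C(p,q)\,t^{-h\kappa}\|f\|_p\|g\|_q\ ,\qquad
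C(p,q)=\left[\Big(\frac{\kappa}{4\pi}\Big)^{\kappa}\frac{p^{1/p}\,q^{1/q}}{p'^{\,1/p'}\,q'^{\,1/q'}}\right]^h .
\end{equation}
\end{lm}

\begin{proof}
Let $0\le g\in L^1\cap L^\infty$. For $0\le\tau\le t$ put
$$
u=P_\tau g\ ,\qquad z=\frac1r=\frac1q-\frac{\kappa\tau}t\ ,\qquad v=\frac{u^{r/2}}{\|u^{r/2}\|_2}\ .
$$
Gross's differentiation formula and the Stroock-Varopoulos inequality give
\begin{equation}
\frac{d}{d\tau}\log\|u\|_r\le\frac\kappa t\int v^2\log v^2-4z(1-z)\,\E(v)\ ;
\end{equation}
see \cite[Section 2.2]{Davies}. Using (\ref{lsilin}) with $\lambda=4z(1-z)t/\kappa$ we find
\begin{equation}\label{gross}
\log\frac{\|P_tg\|_{p'}}{\|g\|_q}\le-h\int_{1/p'}^{1/q}\log\frac{4\pi e^2\,t\,z(1-z)}{\kappa}\,dz
=\log\big(C(p,q)\,t^{-h\kappa}\big)\ .
\end{equation}
The differentiation is needed only for $r\ge2$. The integrand in (\ref{gross}) is symmetric under $z\to1-z$, so the other exponents follow by duality and the semigroup property.
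\end{proof}

For nonnegative $f$ and $g$, the Green function of $L^s$ defines the bilinear form
\begin{equation}\label{phi}
\Phi(f,g)=(f,L^{-s}g)=\frac1{\Gamma(s)}\int_0^\infty t^{s}\,(f,P_tg)\,\frac{dt}t\ .
\end{equation}
The integral diverges if one inserts (\ref{heatbound}) with fixed exponents, so the exponents have to vary with $t$. We do this by a monotone change of variables. The resulting bound is a one-dimensional instance of the inequality behind the moment measures of Cordero-Erausquin and Klartag \cite{CK}.

\begin{lm}\label{varying}
Let $p,q>1$ be step functions of $\omega\in(0,1)$. Suppose that $\kappa=\frac1p+\frac1q-1$ is positive, nondecreasing and not constant, and that $\int_0^1\kappa\,d\omega=s/h$. Put
$$
\eta(\omega)=\int_0^\omega(s-h\kappa)\,d\omega'\ .
$$
Then for nonzero, nonnegative $f,g\in L^1\cap L^\infty$,
\begin{equation}
\log\big(\Gamma(s)\Phi(f,g)\big)\le\int_0^1\Big[\log\big(C(p,q)\|f\|_p\|g\|_q\big)-1-\log\eta\Big]\,d\omega\ .
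\end{equation}
\end{lm}

\begin{proof}
The function $\eta$ is concave and piecewise linear. It vanishes at $0$ and $1$ and is positive in between. Let $G(\omega)=\log(C(p,q)\|f\|_p\|g\|_q)$ and
$$
\phi(\xi)=\min_\omega\big[G(\omega)+\eta'(\omega)\xi\big]\ .
$$
By Lemma \ref{heat} with $t=e^\xi$ we have $\Gamma(s)\Phi(f,g)\le Z:=\int_\R e^{\phi}d\xi$. Since $\eta'$ takes both signs, $e^\phi$ decays exponentially at both ends.

Define $\xi(\omega)$ by $\int_{-\infty}^{\xi(\omega)}e^\phi=\omega Z$, so that $e^{\phi(\xi(\omega))}\xi'(\omega)=Z$. Using $\log(\eta\xi')\le\eta\xi'-1$ we get
\begin{equation}
\log Z\le G+\eta'\xi+\log\xi'\le G+(\eta\xi)'-1-\log\eta\ .
\end{equation}
Now integrate over $\omega$. The product $\eta\xi$ vanishes at both endpoints, because $\xi$ grows only logarithmically there.
\end{proof}

\section{$L^p$-bounds for fractional powers}\label{lp}

We shall embed (\ref{hls}) in a family of inequalities indexed by two integers $i,j\ge0$, in which $f$ and $g$ are raised to higher and higher powers. High powers of $(1+|x|^2)^{-1}$ are nearly Gaussian, and for them Lemma \ref{varying} is nearly sharp. We then descend to $i=j=0$ by induction.

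With $(a)_l=\Gamma(a+l)/\Gamma(a)$, define
\begin{align}
\mu_m&=\pi^h\,\frac{\Gamma(h+m)}{\Gamma(n+m)}\ ,\qquad
c_{jl}=\frac{\Gamma(\sigma)}{4^s\,\Gamma(\beta+j)}\binom jl(\sigma)_l\,(s)_{j-l}\ ,\label{muc}\\
a_{ij}&=\frac{\pi^h\,\Gamma(\sigma)}{4^s\,\Gamma(h)}\,
\frac{\Gamma(\beta+i+j)\,\Gamma(h+i)\,\Gamma(h+j)}{\Gamma(n+i+j)\,\Gamma(\beta+i)\,\Gamma(\beta+j)}\ ,\label{aij}
\end{align}
where $c_{jl}=0$ unless $0\le l\le j$. These numbers come from the Euclidean Green function. For $\rho=(1+|x|^2)^{-1}$ on $\R^n$ one has
$$
\int\rho^{n+m}=\mu_m\ ,\quad
(-\Delta)^{-s}\rho^{\beta+j}=\sum_lc_{jl}\,\rho^{\sigma+l}\ ,\quad
\Phi(\rho^{\beta+i},\rho^{\beta+j})=a_{ij}\ .
$$
The proof, however, uses only (\ref{muc}) and (\ref{aij}). Put
\begin{equation}
w^{i,j}_m=\frac{c_{j,m-i}\,\mu_m}{a_{ij}}\ ,\qquad
\alpha^{i,j}_m=\frac{\beta+i}{n+m}\,w^{i,j}_m\ ,\qquad
x_{ij}=\frac{h+i}{n+i+j}\ .
\end{equation}
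Note that $x_{ij}+x_{ji}=1$. By Lemma \ref{algebra} in the Appendix, $w^{i,j}$ is a probability distribution on $\{i,\dots,i+j\}$.

Let $\rho$ and $\tilde\rho$ be nonzero, nonnegative, integrable simple functions. We write
$$
A_{ij}=\Phi(\rho^{\beta+i},\tilde\rho^{\,\beta+j})\ ,\quad
X_m=\log\frac{\int\rho^{n+m}}{\mu_m}\ ,\quad
Y_m=\log\frac{\int\tilde\rho^{\,n+m}}{\mu_m}\ .
$$
The number $A_{ij}$ is finite, by the contractivity of $P_t$ for small $t$ and by (\ref{heatbound}) with $h\kappa>s$ for large $t$. Define
\begin{equation}\label{Rij}
R_{ij}(\rho,\tilde\rho)=\log\frac{A_{ij}}{a_{ij}}-\sum_m\alpha^{i,j}_mX_m-\sum_m\alpha^{j,i}_mY_m\ ,
\qquad r_{ij}=\sup_{\rho,\tilde\rho}R_{ij}\ .
\end{equation}
Since $\sum_m(n+m)\alpha^{i,j}_m=\beta+i$, the quantity $R_{ij}$ does not change if $\rho$ or $\tilde\rho$ is multiplied by a positive constant. Inequality (\ref{hls}) will follow from $r_{00}\le0$.

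\begin{lm}\label{descent}
For all $i,j\ge0$,
\begin{equation}\label{sub}
r_{ij}\le x_{ij}\,r_{i+1,j}+x_{ji}\,r_{i,j+1}\ .
\end{equation}
\end{lm}

\begin{proof}
Fix a pair with $A_{ij}>0$; the other pairs do not contribute to the supremum. For $c\ge0$ let $\rho_c=\rho/(1+c\rho)$, and let $\rho_\infty$ be the characteristic function of $\{\rho>0\}$. As $c\to\infty$ we have $c\rho_c\to\rho_\infty$. Hence $R_{ij}(\rho_c,\tilde\rho_{\tilde c})$ is continuous on the compact square $[0,\infty]^2$. We replace $(\rho,\tilde\rho)$ by a maximizing pair in this family, which does not decrease $R_{ij}$.

For the new pair,
\begin{equation}\label{crit}
\frac{d}{dc}\Big|_{c=0+}R_{ij}(\rho_c,\tilde\rho)\le0\ ,
\end{equation}
and likewise in the second argument. If the maximum is attained at a finite value of $c$, this holds because $(\rho_c)_{c'}=\rho_{c+c'}$. If it is attained at $c=\infty$, the map $\rho\to\rho_c$ only multiplies $\rho$ by a constant, and the derivative is zero.

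Since $\partial_c\rho_c=-\rho_c^2$, inequality (\ref{crit}) reads
\begin{equation}
\frac{A_{i+1,j}}{A_{ij}}\ge\sum_mw^{i,j}_m\,\frac{\int\rho^{n+m+1}}{\int\rho^{n+m}}
=\frac{a_{i+1,j}}{a_{ij}}\sum_mw^{i+1,j}_{m+1}\,e^{X_{m+1}-X_m}\ .
\end{equation}
The last step is just the definition of $w$. By Jensen's inequality,
$$
\log\frac{A_{ij}}{a_{ij}}\le\log\frac{A_{i+1,j}}{a_{i+1,j}}-\sum_m\big(w^{i+1,j}_m-w^{i+1,j}_{m+1}\big)X_m\ .
$$
Insert the definition of $r_{i+1,j}$, and then repeat the argument for $\tilde\rho$. This gives
\begin{align*}
\log\frac{A_{ij}}{a_{ij}}&\le r_{i+1,j}+\sum_m\big(\alpha^{i+1,j}_m-w^{i+1,j}_m+w^{i+1,j}_{m+1}\big)X_m+\sum_m\alpha^{j,i+1}_mY_m\ ,\\
\log\frac{A_{ij}}{a_{ij}}&\le r_{i,j+1}+\sum_m\alpha^{i,j+1}_mX_m+\sum_m\big(\alpha^{j+1,i}_m-w^{j+1,i}_m+w^{j+1,i}_{m+1}\big)Y_m\ .
\end{align*}
Multiply the first line by $x_{ij}$, the second by $x_{ji}$, and add. By Lemma \ref{algebra} b), the coefficient of $X_m$ becomes $\alpha^{i,j}_m$ and that of $Y_m$ becomes $\alpha^{j,i}_m$. Thus $R_{ij}$ is bounded by the right side of (\ref{sub}).
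\end{proof}

Next we estimate $r_{ij}$ for $N=i+j\ge1$. Let $m(\omega)$ be the nonincreasing step function on $(0,1)$ that takes each value $m$ on an interval of length $w^{i,j}_m$. Define $\tilde m(\omega)$ in the same way from $w^{j,i}$, and put
\begin{equation}\label{pq}
p(\omega)=\frac{n+m(\omega)}{\beta+i}\ ,\qquad q(\omega)=\frac{n+\tilde m(\omega)}{\beta+j}\ .
\end{equation}
These functions satisfy the hypotheses of Lemma \ref{varying}. We have $p,q>1$ because $m\ge i$, $\tilde m\ge j$ and $n>\beta$. We have $\kappa>0$ because $m,\tilde m\le N$ and $2\beta>n$. The function $\kappa$ is nondecreasing, and it is not constant because $N\ge1$. Finally, Lemma \ref{algebra} c) gives $\int_0^1\kappa\,d\omega=s/h$.

The exponents were chosen so that
$$
\int_0^1\log\|\rho^{\beta+i}\|_{p(\omega)}\,d\omega=\sum_m\alpha^{i,j}_m\log\int\rho^{n+m}\ ,
$$
and similarly for $\tilde\rho$. Lemma \ref{varying} therefore yields $r_{ij}\le e_{ij}$, where
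\begin{equation}\label{eij}
e_{ij}=\int_0^1\Big[\log C(p,q)+\frac{\log\mu_m}{p}+\frac{\log\mu_{\tilde m}}{q}-1-\log\eta\Big]d\omega-\log\big(\Gamma(s)\,a_{ij}\big)\ .
\end{equation}
These numbers do not depend on the operator $L$. Their asymptotics are the content of Lemma \ref{asymptotics}.

\begin{proof}[Proof of Theorem \ref{general}]
The coefficients in (\ref{sub}) are the transition probabilities of P\'olya's urn. Iterating (\ref{sub}) $N$ times we obtain
\begin{equation}\label{urn}
r_{00}\le\sum_{i+j=N}\binom Ni\frac{(h)_i\,(h)_j}{(n)_N}\,e_{ij}\ .
\end{equation}
By Stirling's formula the weights in this sum are at most $CN^{-1}(x_{ij}x_{ji})^{h-1}$. The points $x_{ij}$ have spacing $1/(n+N)$ and stay at distance at least $h/(n+N)$ from $0$ and $1$. Hence, by Lemma \ref{asymptotics} a), the terms with $\min\{x_{ij},x_{ji}\}<\delta$ contribute at most $C\delta^h(1+|\log\delta|)$, uniformly in $N$. By Lemma \ref{asymptotics} b), the remaining $e_{ij}$ tend to zero uniformly as $N\to\infty$. Letting $N\to\infty$ and then $\delta\to0$, we conclude that $r_{00}\le0$.

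Now $\alpha^{0,0}_0=\beta/n$ and
$$
a_{00}\,\mu_0^{-2\beta/n}=\frac{\Gamma(\sigma)}{4^s\,\Gamma(\beta)}\,\mu_0^{-2s/n}=S_{n,s}^{-1}\ .
$$
So $r_{00}\le0$ is inequality (\ref{hls}) for $f=\rho^\beta$ and $g=\tilde\rho^{\,\beta}$. By monotone convergence it holds for all nonnegative $f$ and $g$. The general case follows from $|P_tg|\le P_t|g|$.

It remains to dualize. Let $g\in L^2\cap L^{2n/(n+2s)}$. By (\ref{phi}), (\ref{hls}) and the spectral theorem, $g$ belongs to the domain of $L^{-s/2}$. For $u$ in the domain of $L^{s/2}$ we get
\begin{equation}
|(u,g)|\le\|L^{s/2}u\|_2\,\|L^{-s/2}g\|_2\le S_{n,s}^{-1/2}\,\|L^{s/2}u\|_2\,\|g\|_{\frac{2n}{n+2s}}\ .
\end{equation}
Taking the supremum over $g$ gives (\ref{sob}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The inequality follows from Lemma \ref{geom} and Theorem \ref{general}. To see that it is sharp, take normal coordinates at a point of $\Sigma$. By the short time asymptotics of the heat kernel,
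$$
\lim_{\varepsilon\to0}\varepsilon^nP_{\varepsilon^2t}(\varepsilon x,\varepsilon y)=(4\pi t)^{-h}e^{-|x-y|^2/4t}\ .
$$
Test (\ref{hls}) with $f=g=\varphi(x/\varepsilon)$, where $0\le\varphi\in C_c(\R^n)$. Fatou's lemma shows that the best constant in (\ref{hls}) on $\Sigma$ is at least the one on $\R^n$, which is $S_{n,s}^{-1}$ by \cite{Lieb}. A larger constant in (\ref{sob}) would, by duality, give a smaller one in (\ref{hls}).
\end{proof}

We close with what is left open. Theorem \ref{main} gives the $L^2$ Sobolev inequalities that the isoperimetric conjecture predicts, but it does not prove that conjecture. We have not discussed the cases of equality. For submanifolds that are not minimal we do not claim that the coefficient $\frac14$ of $|H|^2$ is the best one; for $s=1$ see \cite{CM}.

\section{Appendix}

Here we prove the two facts about the numbers of Section \ref{lp} that were used above. We write $N=i+j$. The constants $c$ and $C$ are positive and depend only on $n$ and $s$.

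\begin{lm}\label{algebra}
The following identities hold for all $i,j,m\ge0$.
\begin{itemize}
\item[a)] $\sum_mw^{i,j}_m=1$.
\item[b)] $\alpha^{i,j}_m=x_{ij}\big(\alpha^{i+1,j}_m-w^{i+1,j}_m+w^{i+1,j}_{m+1}\big)+x_{ji}\,\alpha^{i,j+1}_m$.
\item[c)] $\sum_m\alpha^{i,j}_m=x_{ij}+x_{ji}\,s/h$.
\end{itemize}
\end{lm}

\begin{proof}
Pascal's rule gives
$$
(\beta+j)\,c_{j+1,l}=(\sigma+l-1)\,c_{j,l-1}+(s+j-l)\,c_{jl}\ .
$$
Moreover $(n+m)\mu_{m+1}=(h+m)\mu_m$. With $m=i+l$ these combine to
\begin{equation}\label{E}
(\beta+N)\,c_{jl}\,\mu_m=(n+m)\,c_{jl}\,\mu_{m+1}-(\sigma+l-1)\,c_{j,l-1}\,\mu_m+(\beta+j)\,c_{j+1,l}\,\mu_m\ .
\end{equation}
From (\ref{aij}) we read off
\begin{equation}\label{ratios}
(\beta+i)\,a_{i+1,j}=(\beta+N)\,x_{ij}\,a_{ij}\ ,\qquad(\beta+j)\,a_{i,j+1}=(\beta+N)\,x_{ji}\,a_{ij}\ .
\end{equation}
Let $b_{ij}=\sum_lc_{jl}\,\mu_{i+l}$. Summing (\ref{E}) over $l$ shows that
$$
(\beta+N)\,b_{ij}=(\beta+i)\,b_{i+1,j}+(\beta+j)\,b_{i,j+1}\ .
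$$
By (\ref{ratios}) the $a_{ij}$ obey the same recursion, and $b_{i0}=a_{i0}$. Induction on $j$ gives $b_{ij}=a_{ij}$, which is a).

To get b), multiply (\ref{E}) by $\frac{\beta+i}{(n+m)(\beta+N)a_{ij}}$. Then use (\ref{ratios}) and
$$
\alpha^{i+1,j}_m-w^{i+1,j}_m=-\frac{\sigma+l-1}{n+m}\,w^{i+1,j}_m\ .
$$

Summing b) over $m$ shows that the left side of c) solves the recursion $y_{ij}=x_{ij}\,y_{i+1,j}+x_{ji}\,y_{i,j+1}$. So do $x_{ij}$ and $x_{ji}$, and hence the right side. For $j=0$ both sides equal $(\beta+i)/(n+i)$, and c) follows by induction on $j$.
\end{proof}

\begin{lm}\label{asymptotics}
The numbers (\ref{eij}) have the following properties.
\begin{itemize}
\item[a)] $e_{ij}\le C\big(1+|\log(x_{ij}x_{ji})|\big)$ for all $N\ge1$.
\item[b)] If $N\to\infty$ and $x_{ij}\to x\in(0,1)$, then $e_{ij}\to0$.
\end{itemize}
\end{lm}

\begin{proof}
We have $\int_0^1(\frac1p+\frac1q)\,d\omega=\beta/h$. So $e_{ij}$ does not change if we replace $\mu_m$, $\mu_{\tilde m}$ and $a_{ij}$ in (\ref{eij}) by $N^h\mu_m$, $N^h\mu_{\tilde m}$ and $N^\beta a_{ij}$. We also note that, as a function of $l$, the weight $w^{i,j}_{i+l}$ is proportional to $b_j(l)\,\mu_{i+l}$, where
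$$
b_j(l)=\binom jl\frac{(\sigma)_l\,(s)_{j-l}}{(h)_j}
$$
is the beta-binomial distribution. Under $b_j$ the law of $v=l/j$ converges, as $j\to\infty$, to the Beta law with density proportional to $v^{\sigma-1}(1-v)^{s-1}$.

a) By symmetry we may assume $i\le j$. Put $y=x_{ij}\le\frac12$. Since $m,\tilde m\in[i,N]$, Stirling's formula shows that $\log(N^h\mu_m)$, $\log(N^h\mu_{\tilde m})$ and $\log(N^\beta a_{ij})$ are bounded in absolute value by $C(1+|\log y|)$. The function $\log C(p,q)$ is bounded, since it extends continuously to the closed triangle of exponents $(\frac1p,\frac1q)$.

It remains to bound $\eta$ from below. By concavity, $\eta(\omega)\ge2\min\{\omega,1-\omega\}\,\eta(\frac12)$, and
$$
\eta(\tfrac12)=\frac h2\int_0^{1/2}\big(\kappa(1-\omega)-\kappa(\omega)\big)\,d\omega\ .
$$
Each of the sets $\{l\le j/3\}$ and $\{l\ge2j/3\}$ has $b_j$-probability at least $c$. The factor $\mu_{i+l}$ varies by a ratio of at most $Cy^{-h}$, so both sets have probability at least $cy^h$ under $w^{i,j}$. The values of $1/p$ on the two sets differ by at least $(\beta+i)j/(3(n+N)^2)\ge cy$. As $1/q$ is nondecreasing, it follows that $\eta(\frac12)\ge cy^{h+1}$. This proves a). It also shows that in the situation of b) the integrand is dominated by $C(1+|\log(\omega(1-\omega))|)$.

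b) Uniformly in $l$,
$$
N^h\mu_{i+l}=\pi^h\big(x+(1-x)v\big)^{-h}+o(1)\ .
$$
Hence the law of $v$ under $w^{i,j}$ converges to the one with density proportional to
$$
v^{\sigma-1}(1-v)^{s-1}\big(x+(1-x)v\big)^{-h}\ .
$$
Because $s+\sigma=h$, the substitution $k=\frac{x(1-v)}{x+(1-x)v}$ turns this into the density $k^{s-1}(1-k)^{\sigma-1}/B$, where $B=\Gamma(s)\Gamma(\sigma)/\Gamma(h)$. Let $k(\omega)$ be the increasing quantile function of this last law. Its mean is $s/h$. The same argument applies to $w^{j,i}$, and we find for every $\omega$
$$
\frac1p\to x+(1-x)k\ ,\quad\frac1q\to1-x+xk\ ,\quad\kappa\to k\ ,\quad
\eta\to\eta_\infty=\frac{k^s(1-k)^\sigma}{B}\ .
$$
The last limit holds since $k^s(1-k)^\sigma$ has the derivative $(s-hk)\,k^{s-1}(1-k)^{\sigma-1}$.

By (\ref{pq}) we have $N^h\mu_m\sim(\pi/(xp))^h$ and $N^h\mu_{\tilde m}\sim(\pi/((1-x)q))^h$. Also $1/p'\to(1-x)(1-k)$ and $1/q'\to x(1-k)$. Inserting this into (\ref{heatbound}), we obtain
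\begin{multline*}
\log C(p,q)+\frac{\log(N^h\mu_m)}p+\frac{\log(N^h\mu_{\tilde m})}q\\
\longrightarrow\ h\Big[\log\pi-k\log\big(4x(1-x)\big)+k\log k+(1-k)\log(1-k)\Big]\ .
\end{multline*}
On the other hand, (\ref{aij}) gives
$$
\log\big(\Gamma(s)N^\beta a_{ij}\big)\longrightarrow h\log\pi+\log B-s\log\big(4x(1-x)\big)\ .
$$
By dominated convergence the terms containing $\pi$, $B$ and $x$ cancel, and
$$
\lim e_{ij}=\int_0^1(hk-s)\log\frac k{1-k}\,d\omega-1\ .
$$
Since $(hk-s)\,d\omega=-d\eta_\infty$, an integration by parts turns the integral into
$$
\int_0^1\frac{\eta_\infty}{k(1-k)}\,dk=\frac1B\int_0^1k^{s-1}(1-k)^{\sigma-1}\,dk=1\ .
$$
Thus the limit is zero.
\end{proof}

\end{document}
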